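\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,enumerate}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Hd}{\mathcal{H}^d}
\newcommand{\CP}{\mathcal{C}}

\begin{document}
\title[Conformal bounds for widths and eigenvalues]{Conformal upper bounds for widths in every codimension and for Schr\"odinger eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $p$-th width of a closed Riemannian $m$-manifold with respect to $d$-dimensional cycles is at most
$C_m(V([g])+p)^{1-d/m}\mu_g(M)^{d/m}$ for every $1\le d\le m-1$. Here $\mu_g(M)$ is the volume and $V([g])$ is the min-conformal volume. This carries the eigenvalue inequalities of Korevaar and Hassannezhad over to Gromov's volume spectrum in arbitrary codimension. In particular, the width-volume inequality holds in every codimension, with a dimensional constant, on manifolds of nonnegative Ricci curvature. We also show that the first conformal eigenvalue alone controls all of these widths, as well as all eigenvalues of Schr\"odinger operators, at the optimal rate of growth in the index.
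\end{abstract}

\subjclass[2020]{53C23, 58J50, 49Q20, 35P15}
\keywords{Volume spectrum, width-volume inequality, min-conformal volume, Schr\"odinger operator, capacitor}
\maketitle
\tableofcontents

\section{Introduction and statement of the results}

This paper concerns upper bounds, uniform in a conformal class, for the volume spectrum and for the spectrum of Schr\"odinger operators. Throughout, $(M,g)$ is a closed connected Riemannian manifold of dimension $m\ge2$ with Riemannian measure $\mu_g$. The eigenvalues of its Laplacian are $0=\lambda_1(\Delta_g)<\lambda_2(\Delta_g)\le\cdots$.

Our model is Hassannezhad's refinement \cite{H1} of a theorem of Korevaar \cite{Kor}. In terms of the \textit{min-conformal volume}
\[
V([g])=\inf\{\mu_{g_0}(M): g_0\in[g],\ {\rm Ricci}_{g_0}\ge-(m-1)\},
\]
it reads
\begin{equation}\label{hass}
\lambda_k(\Delta_g)\le C_m\left(\frac{V([g])+k}{\mu_g(M)}\right)^{\frac2m}.
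\end{equation}
As in Weyl's law, the leading term for large $k$ sees only the dimension and the volume. Inequality \eqref{hass} was extended to Schr\"odinger and Bakry--\'Emery operators in \cite{H2}, and the capacitors used there are our starting point.\\

\noindent\textit{\large Volume spectrum.~}
Let $1\le d\le m-1$. The \textit{width} $\omega_p^d(M,g)$ is the min-max value of the $d$-dimensional volume over $p$-sweepouts of $M$ by mod $2$ cycles (see Section \ref{prelim}). Gromov \cite{G1} proposed the sequence $(\omega_p^d)_{p\ge1}$ as a nonlinear counterpart of the Laplace spectrum. For a fixed metric it grows like $p^{1-d/m}$, by work of Gromov \cite{G2} and Guth \cite{Gu2}. For Weyl laws we refer to \cite{LMN,GL}.

The basic question is whether widths can be bounded by the volume. Some hypothesis is needed: for $m\ge3$ there are metrics of unit volume with $\omega_1^{m-1}$ arbitrarily large (see \cite{Gu1}).

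For hypersurfaces the question is well understood. On surfaces, bounds in terms of area and genus are due to Balacheff and Sabourau \cite{BS} and to Liokumovich \cite{Li}. Glynn-Adey and Liokumovich \cite{GAL} bounded $\omega_1^{m-1}$ by the volume and $V([g])$; see also Sabourau \cite{Sa} for nonnegative Ricci curvature. Wang \cite{Wa} then proved the analogue of \eqref{hass} for all $\omega_p^{m-1}$.

Less is known in higher codimension. Guth's \textit{width-volume inequality} \cite{Gu1} says that a bounded open set $\Omega\subset\R^m$ is swept out by relative $d$-cycles of volume at most $C_m|\Omega|^{d/m}$. Its proof uses the skeleton of a Euclidean lattice. Liokumovich and Zhou \cite{LZ} obtained the corresponding inequality for $1$-cycles in $3$-manifolds of positive Ricci curvature, using minimal surfaces. To our knowledge, no such inequality was available in general codimension, even for $p=1$ and nonnegative Ricci curvature. Our main theorem covers all $d$, all $p$ and all metrics.

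\begin{thm}\label{main}
There is a constant $C_m$, depending only on $m$, such that the following hold for every $(M^m,g)$ and every $1\le d\le m-1$.
\begin{enumerate}[(i)]
\item There is a map $P:M\to\R^{m-d}$, piecewise linear for some smooth triangulation of $M$, such that for every $y\in\R^{m-d}$
\[
\Hd(P^{-1}(y))\le C_m\big(V([g])+1\big)^{1-\frac dm}\mu_g(M)^{\frac dm}.
\]
\item For every $p\in\N^*$,
\begin{equation}\label{mainineq}
\omega_p^d(M,g)\le C_m\big(V([g])+p\big)^{1-\frac dm}\mu_g(M)^{\frac dm}.
\end{equation}
\end{enumerate}
\end{thm}

If ${\rm Ricci}_g\ge-(m-1)\kappa^2$, then $V([g])\le\kappa^m\mu_g(M)$ by scaling. This gives the counterpart of Buser's eigenvalue inequality.

\begin{cor}[Buser type upper bound]\label{buser}
If ${\rm Ricci}_g\ge-(m-1)\kappa^2$ with $\kappa\ge0$, then for all $d$ and $p$
\[
\omega_p^d(M,g)\le C_m\,\kappa^{m-d}\mu_g(M)+C_m\,p^{1-\frac dm}\mu_g(M)^{\frac dm}.
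\]
\end{cor}

The second term has the order of growth of $\omega_p^d$. The first term is optimal for $d=m-1$, as one sees on hyperbolic manifolds of large volume with Cheeger constant bounded below.

\begin{cor}[Width-volume inequality]\label{wv}
If $g$ is conformal to a metric of nonnegative Ricci curvature, then for every $1\le d\le m-1$ there is a piecewise linear map $M\to\R^{m-d}$ all of whose fibers have $d$-volume at most $C_m\,\mu_g(M)^{d/m}$.
\end{cor}

\noindent\textit{\large Schr\"odinger operator.~}
For $q\in C^0(M)$, let $\bar q$ be the mean value of $q$. El Soufi and Ilias \cite{EI} proved that
\begin{equation}\label{ei}
\lambda_2(\Delta_g+q)\le\bar q+m\left(\frac{V_c([g])}{\mu_g(M)}\right)^{\frac2m},
\end{equation}
where $V_c([g])$ is the conformal volume of Li and Yau \cite{LY}. The bounds for higher eigenvalues in \cite{GNY,H2,GNS} rest instead on covering properties of a background metric. Kokarev \cite{Kok} estimated higher eigenvalues by the conformal volume of a map to $S^N$, with a constant depending on $N$. This does not give a bound by $V_c([g])$, which is an infimum over all $N$.

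We show that no covering property is needed. Any bound for the first nonzero eigenvalue that holds throughout a conformal class implies bounds for all the others. Consider the \textit{first conformal eigenvalue}
\[
\Lambda([g])=\sup_{g'\in[g]}\lambda_2(\Delta_{g'})\,\mu_{g'}(M)^{\frac2m}.
\]

\begin{thm}\label{schr}
There is a constant $C_m$, depending only on $m$, such that for every $(M^m,g)$, every $q\in C^0(M)$ and every $k\in\N^*$,
\[
\lambda_k(\Delta_g+q)\le\bar q+C_m\,\Lambda([g])\left(\frac{k}{\mu_g(M)}\right)^{\frac2m}.
\]
\end{thm}

Thus the best constant in Korevaar's inequality for the class $[g]$ equals $\Lambda([g])$, up to a factor depending only on the dimension. The same number controls the volume spectrum.

\begin{thm}\label{link}
Part (i) of Theorem \ref{main} remains true with $V([g])+1$ replaced by $\Lambda([g])^{m/2}$. Moreover, for all $d$ and $p$,
\[
\omega_p^d(M,g)\le C_m\,\Lambda([g])^{\frac{m-d}2}\,p^{1-\frac dm}\,\mu_g(M)^{\frac dm}.
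\]
\end{thm}

Inequality \eqref{ei} with $q=0$ gives $\Lambda([g])\le mV_c([g])^{2/m}$. Also, for $\phi\in C^2(M)$, the Bakry--\'Emery Laplacian $\Delta_\phi=\Delta_g+\nabla\phi\cdot\nabla$ is unitarily equivalent to $\Delta_g+\frac12\Delta_g\phi+\frac14|\nabla\phi|^2$. We obtain the following.

\begin{cor}\label{vc}
For all $q,\phi,k,p$ and $d$ as above,
\begin{align*}
\lambda_k(\Delta_g+q)&\le\bar q+C_m\left(\frac{k\,V_c([g])}{\mu_g(M)}\right)^{\frac2m},\\
\lambda_k(\Delta_\phi)&\le\frac{\|\nabla\phi\|_{L^2}^2}{4\mu_g(M)}+C_m\left(\frac{k\,V_c([g])}{\mu_g(M)}\right)^{\frac2m},\\
\omega_p^d(M,g)&\le C_m\big(p\,V_c([g])\big)^{1-\frac dm}\mu_g(M)^{\frac dm}.
\end{align*}
\end{cor}

\noindent\textbf{The approach.}
We construct a map $F:M\to\R^{m-d}$ as a random series whose $j$-th term moves the plateaus of a family of capacitors by independent vectors of size $2^{-j}$. This spreads a given measure over $\R^{m-d}$ with bounded density. To control the fibers we must also spread the measure $|\nabla F|^m\mu_g$, which is created by the construction itself. So we add a second, smaller series adapted to that measure, then a third, and so on. The total cost is summable because $m-d<m$.

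Several ingredients have precedents. Occupation densities of random series are classical \cite{Ka}, and random maps were used in quantitative topology by Gromov and Guth \cite{GG}. Sweepouts parametrized by polynomials appear in \cite{Gu2}, and modifications of families inside a few small balls appear in \cite{GL}. Lemma \ref{caplambda} combines recursive bisection, as in \cite{BS,GAL}, with the use of the energy density of a sphere-valued map as a conformal factor, which is familiar from eigenvalue optimization \cite{KS}. That a potential of variable sign can be replaced by a nonnegative one without loss is due to Grigor'yan, Nadirashvili and Sire \cite{GNS}; we include a short argument.

\begin{rem}
The constants $C_m$ are not sharp. Inequality \eqref{mainineq} gives the order predicted by Gromov's Weyl law, with a dimensional leading coefficient, but it does not prove that law.
\end{rem}

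\section{Preliminaries and technical tools}\label{prelim}

From now on $n=m-d$, and $C$ denotes constants that depend only on $m$. By a \textit{measure} we mean a probability measure that is absolutely continuous with respect to $\mu_g$. Integrals and norms refer to $\mu_g$ unless another measure is shown.\\

\noindent\textbf{Basic definitions.}
Let $\mathcal Z_d$ be the space of mod $2$ flat $d$-cycles in $M$. Almgren's gluing construction defines a class $\zeta\in H^n(\mathcal Z_d;\Z_2)$ as follows \cite{Al,Gu2}. Let $\Psi$ be a continuous map from a mod $2$ simplicial $n$-cycle $X$ to $\mathcal Z_d$. Subdivide $X$ finely. Extend $\Psi$ from the vertices to a chain map which sends each $i$-simplex, $i\ge1$, to a $(d+i)$-chain of small mass. The image of $X$ has a class in $H_m(M;\Z_2)=\Z_2$ that does not depend on these choices, and this is the value of $\zeta$ on $\Psi$.

A \textit{$p$-sweepout} is a continuous map $\Psi$ from a finite complex to $\mathcal Z_d$ with $\Psi^*\zeta^p\ne0$. As in \cite{LMN}, we also require no concentration of mass: the mass of $\Psi(t)$ in a ball of radius $r$ tends to zero with $r$, uniformly in $t$ and in the center. Then
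\[
\omega_p^d(M,g)=\inf_\Psi\sup_t\mathbf M(\Psi(t)),
\]
where $\mathbf M$ is the mass and $\Psi$ runs over all $p$-sweepouts.\\

\noindent\textbf{Fine triangulations.}
For arbitrarily small $h>0$ there is a smooth triangulation of $M$ whose $m$-simplices have diameter at most $h$ and are, in barycentric coordinates, $C$-bi-Lipschitz to the regular simplex of side $h$. (Apply Whitney's construction \cite[Chapter IV]{Wh} to a Nash embedding, or see \cite{BDG}.) We call it a triangulation of \textit{size $h$}. The letter $\sigma$ denotes a closed $m$-simplex, and a \textit{PL map} is a continuous map that is affine in the barycentric coordinates of each $\sigma$.

Fix points $x_\sigma\in\sigma$ and put $B_\sigma=B(x_\sigma,2h)$. We always take $h$ so small that balls of radius $10h$ are $2$-bi-Lipschitz to Euclidean balls. Then each $B_\sigma$ meets at most $C$ of the others.

For a Lipschitz function $u$, possibly vector-valued, let $\hat u$ be the PL map whose value at a vertex $v$ is the mean of $u$ over $B(v,h)$. The Poincar\'e inequality on $B_\sigma$ gives, for $x\in\sigma$,
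\begin{equation}\label{poinc}
\int_{B_\sigma}|u-\hat u(x)|^2\le Ch^2\int_{B_\sigma}|\nabla u|^2,\qquad
|\nabla\hat u(x)|^2\le Ch^{-m}\int_{B_\sigma}|\nabla u|^2 .
\end{equation}

\noindent\textbf{Capacitors and the min-conformal volume.}
We fix a constant $c=c(m)\in(0,1)$ that is small enough for Lemmas \ref{capV} and \ref{caplambda} below.

\begin{defn}
Let $A\ge0$ and $B>0$. We say that $(M,g)$ has \textit{property $\CP(A,B)$} if for every measure $\nu$ and every $k\in\N^*$ there are Lipschitz functions $f_1,\dots,f_k:M\to[0,1]$ such that the sets $\{f_i>0\}$ are disjoint and
\[
\nu(f_i=1)\ge\frac ck\quad\text{for all }i,\qquad\sum_{i=1}^k\int_M|\nabla f_i|^m\le A+Bk .
\]
\end{defn}

This property is conformally invariant.

\begin{lemma}\label{capV}
$(M,g)$ has property $\CP(CV([g]),C)$.
\end{lemma}

\begin{proof}
This is the argument of \cite[Lemma 2.1]{H2}. Choose $g_0\in[g]$ with ${\rm Ricci}_{g_0}\ge-(m-1)$ and $\mu_{g_0}(M)\le V([g])+1$, and work in the metric $g_0$. By the Bishop--Gromov inequality, any ball of radius $r\le1$ is covered by $C$ balls of radius $r/2$. Under this condition, \cite[Proposition 2.1]{H2} provides sets $F_i\subset G_i$, $1\le i\le k$, with $\nu(F_i)\ge c/k$ and with the $G_i$ disjoint, of one of two kinds:
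\begin{enumerate}[(a)]
\item each $F_i$ is an annulus $B(x,R)\setminus B(x,r)$ with $0\le r<R\le1$, and $G_i=B(x,2R)\setminus B(x,r/2)$;
\item each $G_i$ is the $\frac1{1600}$-neighborhood of $F_i$.
\end{enumerate}
Let $f_i$ be the usual distance cutoff, equal to $1$ on $F_i$ and to $0$ outside $G_i$. In case (a), Bishop's inequality bounds its $m$-energy by $C$. In case (b), its $m$-energy is at most $1600^m\mu_{g_0}(G_i)$. Now sum over $i$.
\end{proof}

\noindent\textbf{Capacitors and the first conformal eigenvalue.}
Write $\Lambda=\Lambda([g])$. The next two lemmas are not needed for Theorem \ref{main}.

\begin{lemma}\label{sphere}
For every measure $\nu$ there is a Lipschitz map $\Phi$ from $M$ to the unit sphere of some $\R^N$ such that
\[
\Big|\int_M\Phi\,d\nu\Big|^2\le\frac12,\qquad\int_M|\nabla\Phi|^m\le C\Lambda^{m/2}.
\]
\end{lemma}

\begin{proof}
Call a Lipschitz function $f$ \textit{admissible} if $\nu(f\ne0)\le\frac12$. Call a sphere-valued map admissible if all its components are. Such maps exist, by a partition of unity, and they satisfy the first inequality by Cauchy--Schwarz.

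Let $\mathcal E$ be the closure in $L^{m/2}$ of the set of functions $|\nabla\Phi|^2$ with $\Phi$ admissible. It suffices to find $e\in\mathcal E$ with $\|e\|_{m/2}\le C\Lambda$. The maps $(\sqrt\theta\,\Phi,\sqrt{1-\theta}\,\Phi')$ show that $\mathcal E$ is convex. The maps $(\cos(\sqrt sf)\Phi,\sin(\sqrt sf))$ show that
\[
e_s:=\cos^2(\sqrt sf)\,e+s|\nabla f|^2\in\mathcal E
\]
whenever $e\in\mathcal E$, $s\ge0$ and $f$ is admissible.

If $m\ge3$, let $e$ be the element of least norm in $\mathcal E$. If $m=2$, use Ekeland's principle to choose $e\in\mathcal E$ such that $\|e'\|_1\ge\|e\|_1-\frac13\|e'-e\|_1$ for all $e'\in\mathcal E$. In both cases, comparing $e$ with $e_s$ to first order in $s$ gives
\begin{equation}\label{hardy}
\int_Mf^2e^{m/2}\le2\int_M|\nabla f|^2e^{m/2-1}\qquad\text{for all admissible }f,
\end{equation}
with the convention $e^0=1$.

Let $u$ be Lipschitz and let $a$ be a $\nu$-median of $u$. Then $(u-a)^+$ and $(u-a)^-$ are admissible. By absolute continuity, the sets $\{u\le a\}$ and $\{u\ge a\}$ have volume bounded below in terms of $\nu$. Hence $\int(u-a)^2\le K\int|\nabla u|^2$ for some $K=K(g,\nu)$. Put $\rho=\max\{e,1/K\}^{1/2}$. Together with \eqref{hardy}, this gives
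\begin{equation}\label{rough}
\int_M(u-a)^2\rho^m\le3\int_M|\nabla u|^2\rho^{m-2}.
\end{equation}

It remains to regularize $\rho$. Take a triangulation of size $h$, and let $r_\sigma^m$ be the mean of $\rho^m$ over $\sigma$. Since $\rho^m$ is integrable, we can take $h$ so small that $hr_\sigma\le1$ for all $\sigma$. Set $\rho_h=\max_\sigma r_\sigma1_{B_\sigma}$, so that $\|\rho_h\|_m\ge\|\rho\|_m$.

Given a smooth function $u$, let $a$ now be a $\nu$-median of $\hat u$. Multiply the first inequality in \eqref{poinc} by $\rho^m(x)$ and average over $x\in\sigma$. By the triangle inequality and $hr_\sigma\le1$, we get
\[
r_\sigma^m\int_{B_\sigma}(u-a)^2\le C\int_\sigma(\hat u-a)^2\rho^m+Cr_\sigma^{m-2}\int_{B_\sigma}|\nabla u|^2 .
\]
The second inequality in \eqref{poinc} and H\"older's inequality give
\[
\int_\sigma|\nabla\hat u|^2\rho^{m-2}\le Cr_\sigma^{m-2}\int_{B_\sigma}|\nabla u|^2 .
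\]
Summing over $\sigma$ and applying \eqref{rough} to $\hat u$, we obtain
\[
\int_M(u-a)^2\rho_h^m\le C\int_M|\nabla u|^2\rho_h^{m-2}.
\]
So the first nonzero eigenvalue of $\rho_h^2g$ is at least $1/C$. The function $\rho_h$ lies between two positive constants. It is therefore an a.e.\ limit of smooth functions with the same bounds, and volumes and eigenvalues converge along such an approximation. We conclude that $\|e\|_{m/2}\le\|\rho_h\|_m^2\le C\Lambda$.
\end{proof}

\begin{lemma}\label{caplambda}
$(M,g)$ has property $\CP(0,C\Lambda^{m/2})$.
\end{lemma}

\begin{proof}
\textbf{Step 1.~}
We claim that for every measure $\nu$ and every $K\in\N^*$ there are Lipschitz functions $f_\pm:M\to[0,1]$ with $f_+f_-=0$ and
\begin{equation}\label{split}
\begin{gathered}
\nu(f_\pm=1)\ge\tfrac1{160},\qquad \nu(f_+=1)+\nu(f_-=1)\ge1-\tfrac1K,\\
\int_M|\nabla f_\pm|^m\le CK^m\Lambda^{m/2}.
\end{gathered}
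\end{equation}

Take $\Phi$ from Lemma \ref{sphere}. The function $|\Phi(x)-\Phi(x')|^2$ is at most $4$, and its $\nu\otimes\nu$-mean is at least $1$. So it is at least $\frac14$ on a set of measure at least $\frac15$.

Let $\xi$ be a standard Gaussian vector in $\R^N$ and put $u=2\langle\Phi,\xi\rangle$. Let $\vartheta$ be the $\nu\otimes\nu$-measure of $\{|u(x)-u(x')|\ge1\}$. Then $\mathbb E\vartheta\ge\frac1{20}$ and $\mathbb E\int|\nabla u|^m\le E_0:=C\Lambda^{m/2}$. Considering the expectation of $\vartheta-(40E_0)^{-1}\int|\nabla u|^m$, we find $\xi$ with $\vartheta\ge\frac1{40}$ and $\int|\nabla u|^m\le40E_0$.

After subtracting a median and possibly changing the sign of $u$, we have $\nu(u\le0)\ge\frac12$ and $\nu(u\ge\frac12)\ge\frac1{160}$. There is an interval $(a,a+\frac1{2K})\subset(0,\frac12)$ whose preimage has $\nu$-measure at most $1/K$. Let $a'$ be its midpoint. Then $f_\pm=\min\{1,4K(u-a')^\pm\}$ satisfy \eqref{split}.

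\textbf{Step 2.~}
Put $\theta=\frac1{2k}$ and $\beta=\frac{160}{159}$. We build a binary tree of functions $f_v$, starting from the constant $1$. Write $\nu_v=\nu(f_v=1)$. If $\nu_v\le\theta$, then $v$ is a leaf. Otherwise, apply Step 1 to the normalized restriction of $\nu$ to $\{f_v=1\}$, with
\[
K_v=\big\lceil C_0(\nu_v/\theta)^{\frac1{2m}}\big\rceil,\qquad C_0=2\sum_{i\ge0}\beta^{-\frac i{2m}} .
\]
The two children of $v$ are $\min\{f_v,f_\pm\}$. Their masses lie between $\nu_v/160$ and $\nu_v/\beta$. So the tree is finite, and every leaf has $\nu_v>\theta/160$.

For $i\ge0$, consider the vertices with $\beta^i\theta<\nu_v\le\beta^{i+1}\theta$. None of them descends from another. Hence their masses add up to at most $1$, and there are at most $2k\beta^{-i}$ of them. The total mass lost in all the splittings is therefore at most
\[
\sum_v\frac{\nu_v}{K_v}\le\frac1{C_0}\sum_{i\ge0}\beta^{-\frac i{2m}}=\frac12 .
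\]
It follows that there are at least $k$ leaves.

The functions at distinct leaves are positive on disjoint sets. At almost every point of such a set, the gradient of the leaf function equals the gradient of one of the functions $f_\pm$ that were used. So the sum of the $m$-energies of the leaves is at most
\[
C\Lambda^{m/2}\sum_vK_v^m\le C\Lambda^{m/2}\sum_{i\ge0}2k\beta^{-i}\beta^{i/2}\le Ck\Lambda^{m/2}.\qedhere
\]
\end{proof}

\noindent\textbf{Coverings by plateaus.}
By iterating property $\CP(A,B)$, we can cover all but an exponentially small part of a measure.

\begin{lemma}\label{cover}
Assume $\CP(A,B)$. Let $\nu$ be a measure, and let $k\ge1$ and $j\ge0$ be integers. There is a family of at most $C(j+1)k$ Lipschitz functions $f_i:M\to[0,1]$ such that
\begin{enumerate}[(I)]
\item $\nu(f_i>0)\le1/k$ for every $i$;
\item at each point, at most $C(j+1)$ of the $f_i$ are nonzero;
\item $\nu\big(M\setminus\bigcup_i\{f_i=1\}\big)\le2^{-mj}$;
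\item $\big\|\sum_i|\nabla f_i|\big\|_m\le C(j+1)(A+Bk)^{1/m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $E=M$. Apply $\CP(A,B)$, with $2k$ functions, to the normalized restriction of $\nu$ to $E$. By disjointness, $k$ of these functions satisfy (I). Keep them, and remove the sets $\{f_i=1\}$ from $E$. This multiplies $\nu(E)$ by at most $1-c/2$. Repeat until (III) holds, which takes at most $C(j+1)$ passes. Each pass contributes at most $1$ to the multiplicity in (II), and at most $(A+2Bk)^{1/m}$ to the norm in (IV).
\end{proof}

\section{Upper bounds for the volume spectrum}

Theorems \ref{main} and \ref{link} will follow from the next proposition.

\begin{prop}\label{key}
Assume that $\mu_g(M)=1$ and that $(M,g)$ has property $\CP(A,B)$. Let $1\le n\le m-1$, $d=m-n$, $D\in\N^*$ and $L=(A+BD)^{1/m}$. Fix a triangulation of size $h$. Then there is a continuous family of PL maps $P_t:M\to\R^n$, $t\in S^D$, with $P_{-t}=-P_t$, such that for all $t\in S^D$ and $y\in\R^n$
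\[
\#\big\{\sigma:\ \min_\sigma|P_t-y|\le Lh\big\}\le CL^nh^{-d}.
\]
\end{prop}

\begin{proof}
Fix an integer $J\ge1$ with $2^{-J}\le Lh$. No constant $C$ below depends on $J$ or $D$. Cubes in $\R^n$ are closed and parallel to the axes, and $Q_0=[-\frac12,\frac12]^n$.

\medskip
\textbf{Step 1: the capacitors.~}
For a nonnegative function $\rho\in L^m$, let $\rho^*$ be the function equal to $h^{-1}\|\rho\|_{L^m(B_\sigma)}$ on the interior of each $\sigma$. Then $\|\rho^*\|_m\le C\|\rho\|_m$.

We define measures $\nu_0,\dots,\nu_J$ recursively, starting from $\nu_0=\mu_g$. Suppose that $s<J$ and that $\nu_s$ is defined. For each $j$ with $s\le j<J$, let $(f_i)_{i\in I_{s,j}}$ be the family given by Lemma \ref{cover} for $\nu_s$, $j$ and
\[
k_{s,j}=\big\lceil D\,2^{(j-s)n+j/2}\big\rceil .
\]
Put
\[
\rho_s=\sum_{j=s}^{J-1}2^{-j}\sum_{i\in I_{s,j}}|\nabla f_i| ,
\]
and let $\nu_{s+1}$ be the normalization of $(\rho_s^*)^m\mu_g$. (If $\rho_s=0$, take $\nu_{s+1}=\mu_g$.) By (IV), and because $n+\frac12\le m-\frac12$,
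\begin{equation}\label{rhos}
\|\rho_s^*\|_m\le CL\sum_{j\ge s}(j+1)\,2^{-j+\frac{(j-s)n+j/2}m}\le CL\,(s+1)\,2^{-s+\frac s{2m}} .
\end{equation}

We take the index sets $I_{s,j}$ to be disjoint subsets of $\N$, and write $I_j=\bigcup_{s\le j}I_{s,j}$. Then
\begin{equation}\label{card}
|I_0|+\dots+|I_j|\le N_j:=DC_1^{j+1}
\end{equation}
for some $C_1=C_1(m)\ge1$. At each point of $M$, at most $C(j+1)^2$ of the functions $f_i$ with $i\in I_j$ are nonzero.

\medskip
\textbf{Step 2: the family of maps.~}
For $t=(t_0,\dots,t_D)\in S^D$, let $\ell_t$ be the polynomial $\ell_t(z)=\sum_lt_lz^l$. It cannot vanish at $D+1$ indices. There are finitely many indices, so by compactness there is $K>0$ such that, for every $t$, the inequality $|K\ell_t(i)|<1$ holds for at most $D$ indices $i$. Set
\[
\tau_i(t)=\max\{-1,\min\{1,K\ell_t(i)\}\}.
\]
These functions are odd and continuous. For each $t$, all but at most $D$ of the numbers $\tau_i(t)$ are equal to $\pm1$, and the sequence $(\tau_i(t))_i$ has at most $D$ changes of sign.

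Let $T:\R\to[-\frac12,\frac12]$ be the odd $1$-periodic function with $T(z)=2z$ on $[-\frac14,\frac14]$ and $T(z)=1-2z$ on $[\frac14,\frac34]$. We apply $T$ to vectors coordinatewise. It sends the uniform distribution on $\R^n/\Z^n$ to the uniform distribution on $Q_0$. For vectors $U_i\in Q_0$, to be chosen in Step 3, define
\[
G_j^t=T\Big(\sum_{i\in I_j}\tau_i(t)f_i\,U_i\Big),\qquad F_j^t=\sum_{l<j}2^{-l}G_l^t,\qquad F^t=F_J^t .
\]
These maps are odd and continuous in $t$, and take values in $[-1,1]^n$. For any choice of the $U_i$,
\begin{equation}\label{grad}
|\nabla F^t|\le C\sum_{s<J}\rho_s .
\end{equation}

We claim that for each $j<J$ there is a finite set $\mathcal N_j\subset S^D$, independent of the $U_i$, with $|\mathcal N_j|\le e^{CD(j+1)}$ and the following property: every $t\in S^D$ has some $t'\in\mathcal N_j$ with
\begin{equation}\label{net}
\sup_M|F_{j+1}^t-F_{j+1}^{t'}|\le4^{-j}/8 .
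\end{equation}
Indeed, if $|\tau_i(t)-\tau_i(t')|\le\eta$ for all $i\in I_0\cup\dots\cup I_j$, then the left side of \eqref{net} is at most $C\eta\sum_l2^{-l}(l+1)^2$. So it is enough to achieve this with $\eta=4^{-j}/C$ for a large $C$.

Divide $[-1,1]$ into at most $3/\eta$ intervals of length at most $\eta$. Classify the parameters $t$ by three data concerning the indices in $I_0\cup\dots\cup I_j$: the set of $i$ with $|\tau_i(t)|<1$, the intervals containing these $\tau_i(t)$, and the signs of the remaining $\tau_i(t)$. By \eqref{card}, the number of classes is at most
\[
(eN_j/D)^D\cdot(3/\eta)^D\cdot2(eN_j/D)^D\le e^{CD(j+1)} .
\]
Choosing one point in each nonempty class proves the claim.

\medskip
\textbf{Step 3: spreading the measures.~}
For $0\le s\le j\le J$, put
\[
a_{s,j}=2^{(j-s)n}\sup\big\{\nu_s(F_j^t\in Q):\ t\in S^D,\ Q\text{ a cube of side }2^{-j}\big\}.
\]
Clearly $0<a_{s,s}\le1$. We choose the vectors $(U_i)_{i\in I_j}$, for $j=0,\dots,J-1$ in turn, so that
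\begin{equation}\label{rec}
1+a_{s,j+1}\le\big(1+C(j+1)2^{-j/4}\big)(1+a_{s,j})\qquad\text{for all }s\le j .
\end{equation}

Suppose that the vectors of all earlier levels are fixed, so that $F_j^t$ is determined. Let the $U_i$, $i\in I_j$, be independent and uniform in $Q_0$. Let $\mathcal Q_j$ be the set of cubes of side $2^{-j-1}(1+2^{-j})$ that meet $[-1,1]^n$ and have their centers in $\frac184^{-j}\Z^n$.

Fix $s\le j$, $t\in\mathcal N_j$ and $Q'\in\mathcal Q_j$. Write $a=a_{s,j}$, $k=k_{s,j}$ and $\gamma=2^{-(j-s)n}$, so that $D/k\le\gamma2^{-j/2}$. Let $E$ be the union of the sets $\{f_i=1\}$ over those $i\in I_{s,j}$ with $|\tau_i(t)|=1$. By (I) and (III),
\begin{equation}\label{bad}
\nu_s(M\setminus E)\le2^{-mj}+D/k\le2\gamma\,2^{-j/2}.
\end{equation}
Consider the random variable
\[
Y=\nu_s\big(E\cap\{F_{j+1}^t\in Q'\}\big),
\]
and condition on the $U_i$ with $i\in I_j\setminus I_{s,j}$.

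For $x\in E$, the argument of $T$ in $G_j^t(x)$ is $\pm U_i$ plus a vector independent of $U_i$, for some $i\in I_{s,j}$. It is therefore uniform modulo $\Z^n$, and $G_j^t(x)$ is exactly uniform in $Q_0$. By Fubini's theorem,
\begin{equation}\label{mean}
\mathbb EY\le2^{jn}\int_{Q'}\nu_s\big(F_j^t\in y+2^{-j}Q_0\big)\,dy\le2^{-n}(1+2^{-j})^n\gamma a .
\end{equation}

Only points of $H=\{F_j^t\in Q'+2^{-j}Q_0\}$ can contribute to $Y$. The cube $Q'+2^{-j}Q_0$ has side at most $2^{1-j}$, so $\nu_s(H)\le2^n\gamma a$. Changing a single vector $U_i$ changes $Y$ by at most $c_i=\nu_s(H\cap\{f_i>0\})$. By (I) and (II),
\[
\sum_{i\in I_{s,j}}c_i^2\le\frac{C(j+1)\,\nu_s(H)}k\le\frac{C(j+1)2^{-j/2}\gamma^2a}D .
\]
McDiarmid's inequality \cite{McD} states that $\mathbb P(Y>\mathbb EY+u)\le\exp(-2u^2/\sum c_i^2)$. Hence, for any $C_2>0$,
\begin{equation}\label{dev}
Y\le\mathbb EY+C_2(j+1)2^{-j/4}\gamma\sqrt a
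\end{equation}
except with probability $\exp(-C_2^2D(j+1)/C)$.

There are at most $e^{CD(j+1)}$ triples $(s,t,Q')$. So, for $C_2=C_2(m)$ large, \eqref{bad}, \eqref{mean} and \eqref{dev} show that some choice of $(U_i)_{i\in I_j}$ satisfies
\[
\nu_s(F_{j+1}^t\in Q')\le\gamma\Big[2^{-n}(1+2^{-j})^na+C(j+1)2^{-j/4}(1+\sqrt a)\Big]
\]
for all of these triples at once.

Now let $t\in S^D$ be arbitrary, and let $Q$ be a cube of side $2^{-j-1}$ meeting $[-1,1]^n$. By \eqref{net}, we have $\{F_{j+1}^t\in Q\}\subset\{F_{j+1}^{t'}\in Q'\}$ for some $t'\in\mathcal N_j$ and $Q'\in\mathcal Q_j$. Multiplying the last display by $2^n/\gamma$ gives \eqref{rec}.

The product of the factors in \eqref{rec} converges, so $a_{s,J}\le C$ for all $0\le s\le J$. A ball of radius $r\ge2^{-J}$ is covered by $C(2^Jr)^n$ cubes of side $2^{-J}$. Therefore
\begin{equation}\label{spread}
\nu_s(|F^t-y|\le r)\le C\,2^{sn}r^n
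\end{equation}
for all $0\le s\le J$, $t\in S^D$, $y\in\R^n$ and $r\ge Lh$.

\medskip
\textbf{Step 4: counting simplices.~}
Let $R=L+\sum_{s<J}\rho_s^*$, and let $R_\sigma\ge L$ be its value on the interior of $\sigma$. Fix $t$ and $y$, and for $r\ge Lh$ put $W_r=\{|F^t-y|\le r\}$. Apply \eqref{spread} to $\nu_0$ and to each $\nu_{s+1}$, and use \eqref{rhos}:
\begin{align*}
\|R\|_{L^m(W_r)}&\le L\,\nu_0(W_r)^{\frac1m}+\sum_{s<J}\|\rho_s^*\|_m\,\nu_{s+1}(W_r)^{\frac1m}\\
&\le CLr^{\frac nm}\Big(1+\sum_{s\ge0}(s+1)\,2^{-s+\frac s{2m}+\frac{sn}m}\Big).
\end{align*}
The series converges because $n\le m-1$. Thus
\begin{equation}\label{energy}
\int_{W_r}R^m\le CL^mr^n\qquad(r\ge Lh).
\end{equation}

Set $P_t=\widehat{F^t}$. This family is odd and continuous in $t$. Suppose that $|P_t(x)-y|\le Lh$ for some $x\in\sigma$. By \eqref{poinc}, H\"older's inequality and \eqref{grad},
\[
h^{-m}\int_{B_\sigma}|F^t-P_t(x)|^2\le C\|\nabla F^t\|_{L^m(B_\sigma)}^2\le C(hR_\sigma)^2 .
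\]
By Chebyshev's inequality, at least half of the volume of $\sigma$ lies in $W_{ChR_\sigma}$.

Let $b_l$ be the number of such simplices with $2^lL\le R_\sigma<2^{l+1}L$. Applying \eqref{energy} with $r=C2^{l+1}Lh$ gives
\[
b_l\,(2^lLh)^m\le CL^m(2^lLh)^n,\qquad\text{that is,}\qquad b_l\le C\,2^{-ld}L^nh^{-d}.
\]
Summing over $l\ge0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{link}]
By scaling, we may assume that $\mu_g(M)=1$. Suppose that $(M,g)$ has property $\CP(A,B)$.

First apply Proposition \ref{key} with $D=1$ and pick one of the maps $P_t$. Perturb its vertex values by less than $Lh$ to get a PL map $P$ of rank $n$ on every $\sigma$. A fiber of $P$ meets at most $CL^nh^{-d}$ simplices. It meets each of them in a convex set of dimension at most $d$, whose $d$-volume is at most $Ch^d$. Hence, for every $y\in\R^n$,
\[
\Hd(P^{-1}(y))\le C(A+B)^{n/m}.
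\]

Next apply Proposition \ref{key} with $D=np$. By Lemma \ref{sweep} in the appendix,
\[
\omega_p^d(M,g)\le C(A+Bnp)^{n/m}+C(m,p)\,h^d
\]
for arbitrarily small $h$. Let $h$ tend to zero. Lemma \ref{capV} now gives Theorem \ref{main}, and Lemma \ref{caplambda} gives Theorem \ref{link}.
\end{proof}

\section{Eigenvalues of Schr\"odinger operators}

\begin{proof}[Proof of Theorem \ref{schr}]
Let $\nu$ be a measure, and take $2k$ functions from Lemma \ref{caplambda}. By disjointness and H\"older's inequality,
\[
\sum_{i=1}^{2k}\int_M|\nabla f_i|^2\le C\Lambda\,k^{\frac2m}\mu_g(M)^{1-\frac2m}.
\]
Also $\int f_i^2\,d\nu\ge c/(2k)$ for each $i$. So $k$ of these functions satisfy
\begin{equation}\label{ray}
\int_M|\nabla f_i|^2\le\Gamma\mu_g(M)\int_Mf_i^2\,d\nu,\qquad\text{where }\ \Gamma=C\Lambda\left(\frac k{\mu_g(M)}\right)^{\frac2m}.
\end{equation}
The number $\Gamma$ does not depend on $\nu$.

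By uniform approximation, we may assume that $q$ is smooth. Put $W=\lambda_k(\Delta_g+q)-q$, and suppose for contradiction that its mean value $\overline W$ exceeds $\Gamma$. For every $\varepsilon>0$, the equation
\[
\Delta_gw+e^{w/\varepsilon}=W
\]
has a smooth solution. Indeed, if $\Delta_gw_0=W-\overline W$, then $w_0-K$ and $w_0+K$ are a subsolution and a supersolution for large $K$.

Evaluating the equation at a maximum of $w$ gives $e^{2w}\le(\max W)^{2\varepsilon}$ on $M$. The mean value of $e^{w/\varepsilon}$ is $\overline W$, so Jensen's inequality gives
\[
\int_Me^{2w+w/\varepsilon}\ge\mu_g(M)\,\overline W^{\,1+2\varepsilon}.
\]
Apply \eqref{ray} to the normalization $\nu$ of $e^{2w+w/\varepsilon}\mu_g$. Integrating by parts, we get
\begin{align*}
\int_M|\nabla(e^wf_i)|^2-W(e^wf_i)^2
&=\int_Me^{2w}\big(|\nabla f_i|^2-f_i^2|\nabla w|^2-e^{w/\varepsilon}f_i^2\big)\\
&\le\Big((\max W)^{2\varepsilon}\Gamma-\overline W^{\,1+2\varepsilon}\Big)\mu_g(M)\int_Mf_i^2\,d\nu .
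\end{align*}
For small $\varepsilon$, the right side is negative. So the $k$ functions $e^wf_i$ are nonzero on disjoint sets, and their Rayleigh quotients for $\Delta_g+q$ are smaller than $\lambda_k(\Delta_g+q)$. This contradicts the min-max principle. Hence $\overline W\le\Gamma$, which is the desired inequality.
\end{proof}

\appendix
\section{From odd families of maps to sweepouts}

The zero sets of a family of PL maps need not vary continuously. For a generic family, however, they degenerate in only a bounded number of simplices at a time. We collapse those simplices to points.

\begin{lemma}\label{sweep}
Let $D=np$, and fix a triangulation of size $h$, where $h$ is small in terms of $(M,g)$ and $p$. Let $P_t:M\to\R^n$, $t\in S^D$, be an odd continuous family of PL maps. Suppose that there are $\delta>0$ and $N$ such that, for each $t$, at most $N$ simplices satisfy $\min_\sigma|P_t|\le\delta$. Then
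\[
\omega_p^d(M,g)\le CNh^d+C(m,p)\,h^d .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: general position.~}
We identify a PL map with the list of its vertex values. Call $\sigma$ \textit{degenerate} for $P$ if the values of $P$ at some $n$ vertices of $\sigma$ are linearly dependent. Otherwise, $0$ is a regular value of $P$ on every face of $\sigma$. In that case $Z_\sigma(P)=\sigma\cap P^{-1}(0)$ is either empty or a $d$-dimensional polytope of mass at most $Ch^d$, whose vertices depend smoothly on $P$. If no simplex is degenerate, then $\sum_\sigma Z_\sigma(P)$ is a mod $2$ cycle.

The maps that have $D+1$ pairwise disjoint degenerate simplices form a symmetric algebraic set of codimension at least $D+1$. An odd family is a section of a vector bundle over $\RP^D$. By transversality, after a perturbation smaller than $\delta$, we may assume that $P_t$ is smooth in $t$ and avoids this set. Then, for each $t$, at most $K=CD$ simplices are degenerate, and at most $N$ simplices meet $P_t^{-1}(0)$.

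We also fix an equatorial sphere $S^n\subset S^D$. We may arrange that $0$ is a regular value of $(t,x)\mapsto P_t(x)$ on the product of $S^n$ with each face of the triangulation.

\medskip
\textbf{Step 2: collapsing.~}
Let $X_\sigma$ be the set of $t$ for which $\sigma$ is degenerate. These sets are closed and symmetric, and no point lies in more than $K$ of them. The same is true of small neighborhoods of them. So there are smooth even functions $\alpha_\sigma,\beta_\sigma:S^D\to[0,1]$ such that $\alpha_\sigma=1$ near $X_\sigma$, $\beta_\sigma=1$ on the support of $\alpha_\sigma$, and at most $K$ of the $\beta_\sigma$ are nonzero at any point.

Order the simplices and put
\[
r_\sigma(t)=h\cdot10^{\sum_{\sigma'\le\sigma}\beta_{\sigma'}(t)}\le10^Kh .
\]
Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. In normal coordinates centered at $x_\sigma$, define
\[
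\pi_{\sigma,t}(z)=\big(1-\alpha_\sigma(t)\,\chi(|z|/r_\sigma(t))\big)z ,
\]
and extend this map by the identity. Let $\Pi_t$ be the composition of all the $\pi_{\sigma,t}$, applied in increasing order. It is smooth in $(t,x)$ and even in $t$. Its Lipschitz constant is at most $C^K$, and it is the identity outside $C(m,p)$ simplices.

Among the simplices with $\alpha_\sigma(t)>0$, the first radius is at least $10h$, and each radius is at least ten times the previous one. So the maps preceding such a $\pi_{\sigma,t}$ move points by at most $\frac29r_\sigma(t)$ in total, and they keep $\sigma$ inside $B(x_\sigma,r_\sigma(t))$. Consequently, $\Pi_t$ is constant on $\sigma$ whenever $\alpha_\sigma(t)=1$.

Define
\[
\Psi(t)=\sum_{\sigma:\ t\notin X_\sigma}(\Pi_t)_\#Z_\sigma(P_t).
\]
The term of $\sigma$ vanishes near $X_\sigma$, so $\Psi$ is continuous in the flat topology. Each $\Psi(t)$ is a cycle: it is the limit of the cycles $(\Pi_t)_\#\sum_\sigma Z_\sigma(P')$ as $P'\to P_t$ through maps with no degenerate simplex. As $\Psi$ is even, it defines a map $\RP^D\to\mathcal Z_d$, and
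\[
\mathbf M(\Psi(t))\le CNh^d+C(m,p)\,h^d .
\]

The mass measure of $\Psi(t)$ is dominated by the $d$-volume measure of the images of the $Z_\sigma(P_t)$, counted with multiplicity. These measures have no atoms and depend weakly continuously on $t$. By compactness, there is no concentration of mass.

\medskip
\textbf{Step 3: the cohomology class.~}
By Step 1, the set
\[
Z=\{([t],x)\in\RP^n\times M:\ P_t(x)=0\}
\]
is a piecewise smooth mod $2$ cycle of dimension $m$. For generic $x$, the odd map $t\mapsto P_t(x)$ from $S^n$ to $\R^n$ has an odd number of antipodal pairs of zeros, by the Borsuk--Ulam theorem. So the projection $Z\to M$ has degree one modulo $2$. The map $([t],x)\mapsto\Pi_t(x)$ is homotopic to this projection, by scaling the $\alpha_\sigma$ to zero, and therefore has the same degree.

Take a fine generic triangulation of $\RP^n$. To each of its simplices $\Sigma$, assign the image of $Z\cap(\Sigma\times M)$ under $([t],x)\mapsto\Pi_t(x)$. This is a chain map that agrees with $\Psi$ on vertices. For $\dim\Sigma\ge1$ the assigned chain has small mass. Indeed, if $\alpha_\sigma=1$ on $\Sigma$, then on $\Sigma\times\sigma$ the map factors through $\Sigma$ and contributes nothing. Otherwise $\Sigma$ stays at a definite distance from $X_\sigma$, and $Z_\sigma(P_t)$ moves with bounded speed.

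The sum of these chains over the $n$-simplices of $\RP^n$ represents the fundamental class of $M$. Hence $\Psi^*\zeta$ is nonzero on $\RP^n$. This means that $\Psi^*\zeta=z^n$, where $z$ generates $H^1(\RP^D;\Z_2)$. Since $z^{np}\ne0$, the map $\Psi$ is a $p$-sweepout.
\end{proof}

\end{document}
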